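\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CN{\mathcal{N}}
\newcommand\CP{\mathcal{P}}
\newcommand\CB{\mathcal{B}}
\newcommand\bG{\mathbf{G}}
\newcommand\bH{\mathbf{H}}
\newcommand\bm{\mathbf{m}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\re{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Control of the disc multiplier]{Control of the disc multiplier by the universal maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the disc multiplier $S$ in the plane satisfies
$$w(\{|Sf|>\lambda\})\lesssim\lambda^{-2}\int|f|^2(\CN w^s)^{1/s}$$
for every weight $w$, where $\CN$ is the maximal function over all rectangles and $s$ is a large absolute constant. This is the weak-type form of an inequality proposed by Stein in the late 1970s, and it involves no truncation and no logarithmic loss. Weak $L^2$ may be replaced by any Lorentz space $L^{2,q}$ with $q>2$, while the inequality is false for $s$ close to $1$. The proof combines two monotonicity formulae for a Gaussian wave packet transform with a time-frequency selection argument.
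\end{abstract}
\maketitle

\section{Introduction}

The disc multiplier is the operator on $L^2(\R^2)$ defined by $\widehat{Sf}=1_{B(0,1)}\widehat f$. Fefferman \cite{Fe} used Besicovitch sets to show that it is unbounded on $L^p$ for every $p\neq2$. The maximal function that detects such sets is the universal maximal function
$$
\CN w(z):=\sup_{T\ni z}\frac1{|T|}\int_Tw,
$$
where $T$ ranges over rectangles of all sizes, shapes and directions. Put $\CN_sw:=(\CN w^s)^{1/s}$. Stein \cite{St} asked whether $\CN$, or a variant such as $\CN_s$, controls $S$ in the sense that\footnote{Throughout, $A\lesssim B$ means $A\leq CB$ with $C$ independent of the functions, sets, weights and scales involved. We ignore the powers of $2\pi$ in Plancherel's theorem.}
\begin{equation}\label{Stein}
\int_{\R^2}|Sf|^2w\lesssim\int_{\R^2}|f|^2\,\CN_sw
\end{equation}
for all weights $w$. The model is the inequality of Córdoba and Fefferman \cite{CF} for singular integrals. Stein's question has motivated the search for maximal functions controlling other oscillatory operators, such as the multipliers of Beltran and Bennett \cite{BB} and the pseudodifferential operators of Beltran \cite{Be}. For the disc multiplier itself, the recent progress has consisted of counterexamples \cite{Ca,CFKOZZ}.

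We show that the answer is positive once $s$ is large and the left hand side is measured in weak $L^2$.

\begin{theorem}\label{Main}
Let $s\geq10^5$. Then
\begin{equation}\label{Weak}
w(\{|Sf|>\lambda\})\lesssim\frac1{\lambda^2}\int_{\R^2}|f|^2\,\CN_sw
\end{equation}
for every measurable $w\geq0$, every $f\in L^2(\R^2)$ and every $\lambda>0$. More generally, if $2<q\leq\infty$ and $s\geq10^5(1-2/q)^{-1}$, then
$$
\|Sf\|_{L^{2,q}(w)}^2\lesssim_q\int_{\R^2}|f|^2\,\CN_sw.
$$
\end{theorem}

The value $10^5$ has no significance, but some lower bound on $s$ is necessary. In Appendix \ref{app:small} we deduce from \cite{CFKOZZ} that \eqref{Weak} fails for all $s$ sufficiently close to $1$. There is therefore a critical exponent strictly between $1$ and $\infty$.

We do not reach $q=2$, so the strong inequality \eqref{Stein} for large $s$ remains open. The distinction may be a real one. Rubio de Francia's square function is of weak type $(2,2)$ for all $A_1$ weights \cite{Kr1}, and the corresponding strong inequality has just been disproved \cite{SS,Kr2}.

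Theorem \ref{Main} has an immediate one-weight consequence.

\begin{corollary}
Let $s=10^5$. If $w^s$ is an $A_1$ weight with respect to the family of all rectangles, that is $\CN w^s\leq Cw^s$, then $S$ maps $L^2(w)$ to $L^{2,\infty}(w)$.
\end{corollary}

We obtain Theorem \ref{Main} from a strong $L^2$ estimate for bounded functions. It says that $S$ can only move mass out of a set along rectangles in which that set is dense.

\begin{theorem}\label{Sets}
Let $\gamma=\frac14\cdot10^{-4}$. If $0<|E|<\infty$ and $|g|\leq1_E$, then
$$
\int_{\R^2}|Sg|^2(\CN1_E)^{-\gamma}\lesssim|E|.
$$
\end{theorem}

Since $\CN1_E=1$ almost everywhere on $E$, Hölder's inequality gives a converse to Fefferman's theorem. For $p$ just below $2$, the norm $\|Sg\|_p$ is large compared with $|E|^{1/p}$ only if $E$ exhibits Besicovitch compression.

\begin{corollary}
If $1\leq p<2$ and $|g|\leq1_E$, then $\int|Sg|^p\lesssim\int(\CN1_E)^{\gamma p/(2-p)}$.
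\end{corollary}

To our knowledge, the earlier positive results on Stein's question either restrict the weight or lose a factor which is infinite for $S$. Carbery, Romera and Soria \cite{CRS} treated radial weights. Bennett, Carbery, Soria and Vargas \cite{BCSV} treated the extension operator for the circle, with weights supported on circles. For general weights, Carbery \cite{Car}, Christ \cite{Ch}, Carbery and Seeger \cite{CS} and Lee, Rogers and Seeger \cite{LRS} found controlling operators for Bochner--Riesz means of positive order, in connection with a question of Córdoba \cite{Co}. Carbery, Iliopoulou and Wang \cite{CIW} controlled the planar extension operator on a ball of radius $R$ by $L^{3/2}$ averages of the weight over tubes, with a loss of $R^\varepsilon$.

In the negative direction, Cairo \cite{Ca} showed that the extension form of Stein's inequality with $s=1$ fails by a logarithm. Cairo and Zhang \cite{CZ} obtained a power loss for certain convex hypersurfaces. Cairo, Gottlieb Fenves, Kovač, Oliveira, Zakharov and Zhang \cite{CFKOZZ} then did so for the circle.

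\textit{Structure of the paper.} Section \ref{sec:strategy} describes the ideas of the proof and their origins. Section \ref{sec:prelim} sets up the wave packet transform. In Section \ref{sec:main} we reduce Theorems \ref{Main} and \ref{Sets} to two estimates, which are proved in Sections \ref{sec:large} and \ref{sec:small}. Two appendices contain some facts about the heat equation and the failure of \eqref{Weak} for small $s$.

\section{Proof strategy}\label{sec:strategy}

This section is informal and is not used later. As in \cite{BB,Be}, we decompose the frequency space into regions on which the multiplier is essentially constant. For the disc these are $y^{-1/2}\times y^{-1}$ boxes at distance $y^{-1}$ from the circle, and the dual objects are $y^{1/2}\times y$ tubes. Let $|g|\leq1_E$. The wave packets of $g$ on tubes where $E$ is dense essentially stay in the region where $\CN1_E$ is large. The problem is to show that the remaining wave packets, of all lengths together, carry little of the mass of $g$.

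For this we let $y$ grow continuously from $1$ to $\infty$. To each tube we attach the amplitude $G$ of $g$ on it and a density $\delta$ of $E$ in it, and we follow the integral of $|G|^2\delta^{-\alpha}$ over all tubes of length $y$, for a small $\alpha>0$. If mass travelled along straight lines, convexity would make this integral decrease, and its dissipation would be the square function that we want to bound. Arguments of this kind go back to the heat flow Bellman functions of Petermichl and Volberg \cite{PV}.

Interference between different directions produces an error term. It is the product of the derivatives of $\delta$ and of $|G|^2$ across the tube. The first factor is square integrable over all tubes because the circle is curved. This is the orthogonality behind Córdoba's argument \cite{Co} and the high-low method of Guth, Maldague and Wang \cite{GMW}. The second factor is square integrable by another monotonicity formula, which rests on an identity of the type found by Carlen \cite{Carl} for coherent state transforms. Neither estimate loses anything in the number of scales.

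With the trivial bound $|G|\lesssim\delta$, these two estimates just fail to control the error. We need to gain a small power of $\delta$. A tube on which $|G|$ is comparable to $\delta$ must contain many places where $g$ correlates strongly with a single plane wave. Only a few frequencies can do so at any one place, so such tubes are rare. We count them by a selection argument in the style of Lacey and Thiele \cite{LT}.

\section{Preliminaries}\label{sec:prelim}

We write $z=(x,t)$ for points of $\R^2$, $(\xi,\tau)$ for the dual variables, and $\la u\ra=(1+u^2)^{1/2}$. A function of $(\xi,\tau)$ is identified with the corresponding Fourier multiplier operator. Fix $\phi\in C^\infty(\R)$ such that $\phi(\xi)=-\sqrt{1-\xi^2}$ for $|\xi|\leq1/2$, $\phi''\sim1$ everywhere, and $\phi'''$ has compact support. Put
$$\sigma:=\tau-\phi(\xi).$$
Throughout this section $E$ is a bounded set of positive measure and $|g|\leq1_E$.

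\subsection{Tubes}

Let $\CP$ be the set of triples $P=(z,v,y)\in\R^2\times\R\times[1,\infty)$, with the measures
$$
d\mu_y:=\sqrt{y/\pi}\,dz\,dv,\qquad d\bm:=d\mu_y\,\frac{dy}y.
$$
For $a=(a_1,a_2)\in\R^2$ put
$$
\Lambda a=\Lambda_{v,y}a:=(\sqrt y\,a_1-y\phi'(v)a_2,\;ya_2).
$$
The tube associated with $P$ is $T(P):=z+\Lambda[-1,1]^2$, and $DT(P)$ denotes its concentric dilate. For a kernel $K$ we write
$$
K\star u(P):=\int_{\R^2}K(a)\,u(z-\Lambda a)\,da.
$$
This operator has multiplier $\widehat K(\zeta_1,\zeta_2)$, where $\zeta_1=\sqrt y\,\xi$ and $\zeta_2=y(\tau-\phi'(v)\xi)$. We use the normalised derivatives
$$
\partial_1:=\sqrt y\,\partial_x,\qquad\partial_2:=y^{-1/2}\partial_v,\qquad L:=y(\partial_t-\phi'(v)\partial_x),
$$
and put $\Delta:=\partial_1^2+\partial_2^2$. All three derivatives are skew-adjoint on $L^2(\mu_y)$. On $K\star u$, the operators $\partial_1$ and $L$ act by differentiating $K$ in $a_1$ and $a_2$ respectively. When no argument is displayed, $\phi''$ and $\phi'''$ are evaluated at $v$.

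\subsection{The wave packet transform}

Let $\Xi:=\sqrt y(\xi-v)$. By Taylor's formula,
$$
\phi_2(\Xi):=y\big[\phi(\xi)-\phi(v)-\phi'(v)(\xi-v)\big]=\tfrac12\phi''\,\Xi^2+y^{-1/2}\phi_3(\Xi),
$$
where $\phi_3$ and each of its derivatives are $O(\la\Xi\ra^3)$, uniformly in $v$ and $y$. Fix $\chi\in C_c^\infty(-1/4,1/4)$ equal to $1$ on $[-1/8,1/8]$, and define functions on $\CP$ by
$$
G:=e^{-\Xi^2/2}e^{-y^2\sigma^2/2}\chi(\xi)g,\qquad H:=iy\sigma G,
$$
$$
X:=|G|^2,\qquad Y:=2\re(\overline GH).
$$
They are Schwartz functions of $(z,v)$, locally uniformly in $y$, and this justifies all the integrations by parts below. We abbreviate
$$
\bG:=|G|+|\Xi G|+|\phi_3(\Xi)G|,\qquad\bH:=|H|+|\Xi H|+|\phi_3(\Xi)H|.
$$
Since $\sqrt{y/\pi}\int e^{-\Xi^2}dv=1$, Plancherel's theorem gives
\begin{equation}\label{Planch}
\int\bG^2\,d\mu_y\lesssim|E|,\qquad\int\bH^2\,d\bm\lesssim|E|.
\end{equation}

\begin{lemma}\label{Identities}
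We have $|\partial_2Y|\leq2|\Xi G||H|+2|G||\Xi H|$ and
\begin{gather}
(\partial_1X)^2+(\partial_2X)^2=4X|\Xi G|^2,\label{Grad}\\
\Delta X=4|\Xi G|^2-2X,\qquad\Delta|H|^2=4|\Xi H|^2-2|H|^2,\label{Lap}\\
LX=Y+\tfrac12\phi''\partial_1\partial_2X+e_1,\label{Transport}\\
(y\partial_y+\tfrac12)X=\tfrac14(\partial_1^2-\partial_2^2)X-2|H|^2+LY-\tfrac12\phi''\partial_1\partial_2Y+e_2,\label{Evolution}
\end{gather}
where $|e_1|\leq2y^{-1/2}|G|\bG$ and $|e_2|\leq2y^{-1/2}\bG\bH$.
\end{lemma}

\begin{proof}
Let $A,B\in\{G,H\}$. Then $\partial_2A=\Xi A$ and $\partial_2(\Xi A)=\Xi^2A-A$, while $\partial_1-i\Xi$ is an imaginary scalar. Hence
$$
\partial_1(A\overline B)=i(\Xi A\,\overline B-A\,\overline{\Xi B}),\qquad\partial_2(A\overline B)=\Xi A\,\overline B+A\,\overline{\Xi B}.
$$
This gives \eqref{Grad} and the bound for $\partial_2Y$. Differentiating again,
\begin{gather*}
\partial_1^2|A|^2=2|\Xi A|^2-2\re(\overline A\,\Xi^2A),\\
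\partial_2^2|A|^2=2|\Xi A|^2+2\re(\overline A\,\Xi^2A)-2|A|^2,\\
\partial_1\partial_2(A\overline B)=i(\Xi^2A\,\overline B-A\,\overline{\Xi^2B}).
\end{gather*}
The first two lines give \eqref{Lap}. The multiplier of $L$ differs from $i(y\sigma+\phi_2(\Xi))$ by an imaginary scalar, so the third line gives
$$
L(A\overline B)=(iy\sigma A)\overline B+A\,\overline{iy\sigma B}+\tfrac12\phi''\partial_1\partial_2(A\overline B)+iy^{-1/2}\big(\phi_3A\,\overline B-A\,\overline{\phi_3B}\big).
$$
With $A=B=G$ this is \eqref{Transport}. With $A=H$ and $B=G$ it yields
$$
2\re(\overline G\,iy\sigma H)=-2|H|^2+LY-\tfrac12\phi''\partial_1\partial_2Y+e_2.
$$
Finally, $y\partial_yG=-\frac12\Xi^2G+iy\sigma H$ and $-\re(\overline G\,\Xi^2G)=\frac14(\partial_1^2-\partial_2^2)X-\frac12X$, so \eqref{Evolution} follows.
\end{proof}

\subsection{The density of a set in a tube}

For $y>0$ define
$$
h:=e^{y\partial_x^2}1_E,\qquad b:=h^{3/4},\qquad\nu:=b^{-1/2}(\partial_1b)^2.
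$$
All three vanish on the lines $\{t=\text{const}\}$ that meet $E$ in a null set. The following facts are proved in Appendix \ref{app:heat}.

\begin{lemma}\label{Heat}
The functions $b$, $\partial_1b$, $\partial_1^2b$ and $y\partial_yb$ are bounded, and $y\partial_yb\geq\partial_1^2b$. Moreover,
\begin{equation}\label{Half}
\int_0^\infty\!\!\int\sqrt y\,|\xi|\,|\widehat b(\xi,\tau)|^2\,d\xi\,d\tau\,\frac{dy}y\lesssim|E|.
\end{equation}
If $W(x,t)=W_0(t)\la(x-x_0(t))/\sqrt{y_0}\ra^{-14}$ with $W_0\geq0$, then
\begin{equation}\label{Carleson}
\int_0^{y_0}\!\!\int\nu W\,dz\,\frac{dy}y\lesssim\int_EW.
\end{equation}
\end{lemma}

Let $\omega=c\la\cdot\ra^{-20}$ have integral $1$, and put $K(a):=\omega(a_1)(4\pi)^{-1/2}e^{-a_2^2/4}$. The \emph{density} of $E$ at $P$ is
$$
\delta(P):=K\star b(P)\in(0,1],
$$
where $b$ is taken at the same value of $y$ as $P$. The heat flow changes $\omega$ only by bounded factors, so $K\star h\sim K\star1_E$. Since $h\leq b$, Jensen's inequality gives
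\begin{equation}\label{Compare}
K\star1_E\lesssim\delta\lesssim(K\star1_E)^{3/4}.
\end{equation}
The variation of the density across the tube is measured by
$$
\Gamma:=|\partial_1\widetilde\delta|+\sum_{j=0}^2|\partial_1L^j\delta|,\qquad\text{where }\widetilde\delta:=\big[(1+\la a_1\ra^2/36)K\big]\star b.
$$

\begin{lemma}\label{Density}
We have
\begin{gather}
y\partial_y\delta\geq2L^2\delta+\partial_1^2\widetilde\delta,\label{Super}\\
\partial_2\delta=-2\phi''\partial_1L\delta,\qquad|\partial_2\delta|+|\partial_2L\delta|\lesssim\Gamma,\label{Tilt}\\
\int\Gamma^2\,d\bm\lesssim|E|,\label{Orth}\\
\Gamma^2\lesssim\delta^{1/2}\,K_1\star\nu,\qquad\text{where }K_1(a):=\la a_1\ra^{-16}\la a_2\ra^4e^{-a_2^2/4}.\label{CS}
\end{gather}
\end{lemma}

\begin{proof}
The multiplier of $K\star{}$ is $\widehat\omega(\zeta_1)e^{-\zeta_2^2}$. We have $y\partial_ye^{-\zeta_2^2}=-2\zeta_2^2e^{-\zeta_2^2}$. Also, $y\partial_y\widehat\omega(\zeta_1)$ is the Fourier transform of $-\frac12(a_1\omega)'=(\la a_1\ra^2\omega/36)''$. Together with $y\partial_yb\geq\partial_1^2b$, this proves \eqref{Super}. The formulae $\partial_2\zeta_2=-\phi''\zeta_1$ and $\partial_2L=L\partial_2-\phi''\partial_1$ give \eqref{Tilt}.

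Each term of $\Gamma$ is obtained from $b$ by a multiplier of size $O(|\zeta_1|e^{-\zeta_2^2/2})$. Since $\phi''\sim1$, the change of variables $v\mapsto\zeta_2$ shows that
$$
\sqrt y\int\zeta_1^2e^{-\zeta_2^2}\,dv\lesssim|\zeta_1|.
$$
Thus \eqref{Orth} follows from \eqref{Half}. Finally, $\Gamma\lesssim[\la a_1\ra^{-18}\la a_2\ra^2e^{-a_2^2/4}]\star(b^{1/4}\nu^{1/2})$. The Cauchy--Schwarz inequality and $K\star b^{1/2}\leq\delta^{1/2}$ give \eqref{CS}.
\end{proof}

\subsection{Pointwise bounds}

Fix $\theta\in C_c^\infty(-1,1)$ with $\int\theta=1$, and let $A:=|\theta(\Xi)g|$, a function on $\CP$. It measures the correlation of $g$ with the frequency $v$ on a horizontal segment of length $\sqrt y$. For $D\geq2$ put $D_0:=2\sqrt{\log D}$, and let $d_D(z,v,y)$ be the Lebesgue measure of the set of $(a,n)\in\R^2\times\R$ such that
\begin{equation}\label{Coherent}
|a_1|<D,\quad|a_2|<D_0,\quad|n|<D,\quad A(z-\Lambda a,\,v+n/\sqrt y,\,y)>1/D.
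\end{equation}

\begin{lemma}\label{Pointwise}
We have $\bG\lesssim\la v\ra^{-2}K\star1_E\lesssim\delta$, and $\bG\lesssim D^{-1/4}\delta+d_D$ for every $D\geq2$.
\end{lemma}

\begin{proof}
Write $e^{-y^2\sigma^2/2}=(2\pi)^{-1/2}\int e^{-a_2^2/2}e^{-ia_2y\sigma}da_2$. Up to a unimodular constant, $e^{-ia_2y\sigma}$ is $e^{ia_2\phi_2(\Xi)}$ followed by translation by $\Lambda(0,a_2)$. So each term of $\bG$ is bounded by a Gaussian average of translates of $|m(\Xi)g|$, where
$$
m(\Xi)=p(\Xi)\,e^{-\Xi^2/2+ia_2\phi_2(\Xi)}\chi(v+\Xi/\sqrt y),\qquad p\in\{1,\Xi,\phi_3\}.
$$
Take $\widetilde\theta\in C_c^\infty$ equal to $1$ on $[-1,1]$, and write $m(\Xi)=\int m(\Xi)\widetilde\theta(\Xi-n)\,\theta(\Xi-n)\,dn$. On the support of $m\,\widetilde\theta(\cdot-n)$ we have $\la\Xi\ra\gtrsim\la n\ra+\la v\ra$. The inverse Fourier transform of this function is therefore $O(\la a_2\ra^{22}\la v\ra^{-2}\la n\ra^{-2}\la a_1\ra^{-22})$, and
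\begin{equation}\label{Gbound}
\bG\lesssim\la v\ra^{-2}\iint\la a_1\ra^{-22}\la n\ra^{-2}e^{-a_2^2/3}A(z-\Lambda a,\,v+n/\sqrt y,\,y)\,da\,dn.
\end{equation}

Let $\epsilon_j:=\int_j^{j+1}1_E(x-\sqrt y\,u,t)\,du$. For every value of $v$ we have $A(z,v,y)\lesssim\sum_j\la j\ra^{-40}\epsilon_j\lesssim1$. With \eqref{Gbound} and \eqref{Compare}, this proves the first claim.

Next, $\epsilon_j\lesssim h(x-\sqrt y\,u,t)$ for $u\in[j,j+1]$, so $A^{3/4}\lesssim\int\la u\ra^{-30}b(x-\sqrt y\,u,t)\,du$. Hence
$$
\iint\la a_1\ra^{-21}\la n\ra^{-3/2}e^{-a_2^2/4}A^{3/4}(z-\Lambda a,\,v+n/\sqrt y,\,y)\,da\,dn\lesssim\delta.
$$
If any one of the four conditions in \eqref{Coherent} fails, the integrand in \eqref{Gbound} is at most a constant times $D^{-1/4}$ times this last integrand. Where they all hold, it is bounded. This proves the second claim.
\end{proof}

\subsection{Almost orthogonality}

We need a weak Bessel inequality for disjoint tiles. It is standard in time-frequency analysis (compare \cite{LT}), and we include the short proof.

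\begin{lemma}\label{Bessel}
Consider finitely many triples $(x_i,\xi_i,r_i)\in\R\times\R\times(0,\infty)$. Assume that the intervals $I_i:=(x_i-r_i,x_i+r_i)$ and $I_j$ are disjoint whenever $i\neq j$ and $|\xi_i-\xi_j|\leq4/\min(r_i,r_j)$. If $u\in L^2(\R)$ satisfies $|[\theta(r_i(\xi-\xi_i))u](x_i)|>\eta$ for all $i$, then
$$\sum_ir_i\lesssim\eta^{-2}\|u\|_2^2.$$
\end{lemma}

\begin{proof}
The hypothesis gives functions $\varphi_i$ with $\la u,\varphi_i\ra>\eta r_i$, with $|\varphi_i(x)|\lesssim\la(x-x_i)/r_i\ra^{-2}$, and with Fourier support in $\{|\xi-\xi_i|\leq1/r_i\}$. Thus $\eta\sum r_i\leq\|u\|_2\|\sum\varphi_i\|_2$. If $r_j\leq r_i$, then
$$
|\la\varphi_i,\varphi_j\ra|\lesssim\int_{I_j}\la(x-x_i)/r_i\ra^{-2}dx,
$$
and the left hand side vanishes unless $|\xi_i-\xi_j|\leq2/r_j$. For fixed $i$, the intervals $I_j$ with these two properties are pairwise disjoint. Hence $\|\sum\varphi_i\|_2^2\lesssim\sum r_i$.
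\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{Sets}}\label{sec:main}

From now on $\alpha:=10^{-4}$, so that $\gamma=\alpha/4$. The heart of the paper is the following estimate, which is proved in Section \ref{sec:small}.

\begin{theorem}\label{Key}
If $E$ is bounded, $|E|>0$ and $|g|\leq1_E$, then
$$
\int_{\CP}|H|^2\delta^{-\alpha}\,d\bm\lesssim|E|.
$$
\end{theorem}

Let $\beta$ be a smooth function supported in the disc of radius $1/8$ centred at $(0,-1)$. Fix $\vartheta\in C_c^\infty(1,2)$ with $\int\vartheta(u)\,du/u=1$, and put $\vartheta_1(u):=\vartheta(u)u^{-1}e^{u^2/2}$. For $f\in L^2$ define
$$
F:=e^{-\Xi^2/2}\vartheta_1(y\sigma)\beta f.
$$
On the support of $\beta$ we have $\chi(\xi)=1$ and $1_{B(0,1)}=1_{\{\sigma>0\}}=\int_1^\infty\vartheta(y\sigma)\,dy/y$. By Plancherel's theorem,
\begin{equation}\label{Reproduce}
\la\beta Sf,g\ra=i\int_{\CP}F\overline H\,d\bm,\qquad\int_{\CP}|F|^2\,d\bm\lesssim\|f\|_2^2.
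\end{equation}
The second estimate we need is more elementary, and is proved in Section \ref{sec:large}.

\begin{proposition}\label{Tails}
Let $D\geq1$, and let $\CP_D$ be the set of $P$ such that $f=0$ almost everywhere on $DT(P)$. Then $\int_{\CP_D}|F|^2\,d\bm\lesssim D^{-2}\|f\|_2^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Sets}]
By Fatou's lemma and the monotonicity of $\CN$, we may assume that $E$ is bounded. We claim that if $0<\epsilon\leq1$ and $f$ vanishes outside $\{\CN1_E\leq\epsilon\}$, then
\begin{equation}\label{Claim}
|\la Sf,g\ra|\lesssim\epsilon^{\alpha/4}\|f\|_2|E|^{1/2}.
\end{equation}
By duality this gives $\int_{\{\CN1_E\leq\epsilon\}}|Sg|^2\lesssim\epsilon^{\alpha/2}|E|$, and the theorem follows on summing over dyadic $\epsilon$. In proving \eqref{Claim} we may assume that $\epsilon$ is small.

By a partition of unity, $S$ is a finite sum of rotations of operators $\beta S$, plus convolution with a Schwartz function $k$. For the latter,
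$$
|\la k*f,g\ra|^2\lesssim|E|\int_E|k|*|f|^2\lesssim|E|\int|f|^2\CN1_E\leq\epsilon|E|\|f\|_2^2.
$$
As $\CN$ commutes with rotations, it remains to estimate $\la\beta Sf,g\ra$.

Split the first integral in \eqref{Reproduce} according to whether $\delta\leq\epsilon^{1/2}$. By Theorem \ref{Key} and the Cauchy--Schwarz inequality, the region $\{\delta\leq\epsilon^{1/2}\}$ contributes $O(\epsilon^{\alpha/4}\|f\|_2|E|^{1/2})$.

Suppose now that $\delta(P)>\epsilon^{1/2}$, and let $z'\in DT(P)$ with $D\geq1$. Every parallelogram lies in a rectangle of comparable area. So \eqref{Compare} and a dyadic decomposition of $K$ give
$$
\epsilon^{2/3}\lesssim K\star1_E(P)\lesssim D^2\,\CN1_E(z').
$$
If $D=c\epsilon^{-1/6}$ with $c$ small, it follows that $\CN1_E>\epsilon$ on $DT(P)$, and hence $P\in\CP_D$. By Proposition \ref{Tails} and \eqref{Planch}, this region contributes $O(\epsilon^{1/6}\|f\|_2|E|^{1/2})$. This proves \eqref{Claim}.
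\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $w$ is not zero almost everywhere, so that $\CN_sw>0$. For $k\in\Z$ let $\Omega_k:=\{w>2^k\}$. Write $f=\sum_{j\geq0}f_{k,j}$, where
$$
f_{k,0}:=f1_{\{\CN_sw>2^{k-1}\}},\qquad f_{k,j}:=f1_{\{2^{k-j-1}<\CN_sw\leq2^{k-j}\}}\quad(j\geq1).
$$
For $j\geq1$ we have $\CN1_{\Omega_k}\leq2^{-js}$ wherever $f_{k,j}\neq0$. Let $E$ be a subset of $\Omega_k\cap\{|Sf_{k,j}|>\lambda\}$ of finite measure, and put $g:=1_ESf_{k,j}/|Sf_{k,j}|$. Theorem \ref{Sets} gives
$$
\lambda|E|\leq|\la f_{k,j},Sg\ra|\lesssim2^{-js\gamma/2}\|f_{k,j}\|_2|E|^{1/2}.
$$
That is, $\|1_{\Omega_k}Sf_{k,j}\|_{2,\infty}\lesssim2^{-js\gamma/2}\|f_{k,j}\|_2$. We combine this with the $L^2$-boundedness of $S$ and the inequality $\|u\|_{2,q}\lesssim\|u\|_2^{2/q}\|u\|_{2,\infty}^{1-2/q}$. Since $s\gamma(1-2/q)\geq2$, we obtain
$$
\|1_{\Omega_k}Sf_{k,j}\|_{2,q}\lesssim2^{-j}\|f_{k,j}\|_2,
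$$
which is also true for $j=0$. Finally, $w\leq\sum_k2^{k+1}1_{\Omega_k}$. Minkowski's inequality in $L^{q/2}(d\lambda/\lambda)$, the normability of $L^{2,q}$ and the Cauchy--Schwarz inequality yield
\begin{align*}
\|Sf\|^2_{L^{2,q}(w)}&\lesssim\sum_k2^k\|1_{\Omega_k}Sf\|_{2,q}^2\\
&\lesssim\sum_{j\geq0}2^{-3j/2}\sum_k2^k\|f_{k,j}\|_2^2\lesssim\int|f|^2\,\CN_sw.\qedhere
\end{align*}
\end{proof}

\section{Tubes of large density: proof of Proposition \ref{Tails}}\label{sec:large}

We truncate the wave packets in space without losing their cancellation on the circle. This is possible because $\Pi:=1-\xi^2-\tau^2$ is the multiplier of a differential operator.

Put $\ell:=y\sigma+\phi_2(\Xi)$, so that $(\Xi,\ell)$ is a translate of $(\zeta_1,\zeta_2)$. For $|\xi|\leq1/2$ we have $\Pi=-\sigma(\tau+\phi(\xi))$. Hence $F=y\Pi\,M(\Xi,\ell)f$, where
$$
M(\Xi,\ell):=-e^{-\Xi^2/2}\,\frac{\vartheta_1(y\sigma)}{y\sigma}\,\frac{\beta(\xi,\tau)}{\tau+\phi(\xi)}.
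$$
Let $\varrho:=1+\sqrt y\,(|v|-1/8)_+$. On the support of $M$ we have $\varrho\lesssim\la\Xi\ra$ and $|\ell|\lesssim\la\Xi\ra^2$. So every Schwartz seminorm of $M$, as a function of $(\Xi,\ell)$, is $O(\varrho^{-N})$ for each $N$.

Take $\eta\in C_c^\infty((-1,1)^2)$ equal to $1$ near the origin, and define $M_D$ by $M_D^\vee(a):=(1-\eta(a/D))M^\vee(a)$. The convolution kernel of $y\Pi(M-M_D)$ is supported in $\Lambda[-D,D]^2$. Therefore $F=y\Pi M_Df$ on $\CP_D$. Since $\la y\sigma\ra\lesssim\la\ell\ra\la\Xi\ra^2$, for each $N$ we have
$$
|M_D|\lesssim D^{-1}\big(\varrho\la\Xi\ra\la y\sigma\ra\big)^{-N}.
$$
If $|\xi|\leq1/2$, then $|y\Pi|\lesssim|y\sigma|\la\sigma\ra$. If $|\xi|>1/2$, then $|y\Pi|\lesssim y\la\xi\ra^4\la\sigma\ra^2$ and $\varrho\la\Xi\ra\gtrsim\sqrt y\la\xi\ra$. In both cases
$$
|y\Pi M_D|\lesssim D^{-1}\la\Xi\ra^{-1}\big(|y\sigma|\la y\sigma\ra^{-2}+y^{-1}\big).
$$
The square of the right hand side has integral $O(D^{-2})$ with respect to $\sqrt y\,dv\,dy/y$ on $\R\times[1,\infty)$, uniformly in $(\xi,\tau)$. The proposition follows from Plancherel's theorem. \qed

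\section{Tubes of small density: proof of Theorem \ref{Key}}\label{sec:small}

The error terms will be expressed through $\bH$ and the three functions
$$
R:=y^{-1/2}\bG\delta^{-\alpha},\qquad Z:=X^{(\alpha-1)/2}|\partial_1X|,\qquad\Theta:=\Gamma\,(\bG/\delta)^{1/2}\delta^{-2\alpha},
$$
with $Z:=0$ where $X=0$. By Lemma \ref{Pointwise}, $\bG^2\delta^{-2\alpha}\lesssim\bG\lesssim\la v\ra^{-2}K\star1_E$. Hence
\begin{equation}\label{Rbound}
\int\bG^2\delta^{-2\alpha}\,d\mu_y\lesssim\sqrt y\,|E|,\qquad\int R^2\,d\bm\lesssim|E|.
\end{equation}
The other two functions obey the same bound.

\begin{proposition}\label{Interference}
$\int Z^2\,d\bm\lesssim|E|$.
\end{proposition}

\begin{proposition}\label{Gain}
$\int\Theta^2\,d\bm\lesssim|E|$.
\end{proposition}

In the next two subsections, integrals with no measure displayed are taken with respect to $\mu_y$. Note that $y\frac d{dy}\int B=\int(y\partial_y+\frac12)B$.

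\subsection{Reduction to Propositions \ref{Interference} and \ref{Gain}}

Let $0<\kappa\leq1$ and $\rho:=\delta+\kappa$. Put $\psi:=\rho^{-\alpha}$, and denote its derivatives with respect to $\delta$ by $\psi'$ and $\psi''$. All constants will be independent of $\kappa$. Define
$$
U_1:=\rho^{-\alpha/2}|H|,\qquad U_2:=\rho^{-1-\alpha/2}|G||L\delta|.
$$
Since $\bG\lesssim\delta\leq1$, we have
\begin{equation}\label{Bookkeeping}
\rho^{-1-\alpha}\Gamma\bG\lesssim\Theta,\qquad\rho^{-1-\alpha}\Gamma|\partial_1X|\lesssim\Theta Z.
\end{equation}

Consider $I(y):=\int X\psi$. As $\psi'<0$, \eqref{Evolution} and \eqref{Super} give $yI'(y)\leq I_1+I_2+I_3$, where
\begin{align*}
I_1&:=\int\tfrac14\psi(\partial_1^2-\partial_2^2)X+X\psi'\partial_1^2\widetilde\delta,\\
I_2&:=\int\psi\big(-2|H|^2+LY-\tfrac12\phi''\partial_1\partial_2Y+e_2\big),\\
I_3&:=2\int X\psi'L^2\delta.
\end{align*}

In $I_1$ we move both derivatives onto $\psi$. By \eqref{Tilt},
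$$
-\partial_2^2\delta=2\phi''\partial_1\partial_2L\delta+2y^{-1/2}\phi'''\partial_1L\delta.
$$
So, with $\Gamma_0:=\frac14\partial_1\delta+\frac12\phi''\partial_2L\delta+\partial_1\widetilde\delta=O(\Gamma)$,
$$
I_1=\int\tfrac14X\psi''\big((\partial_1\delta)^2-(\partial_2\delta)^2\big)+X\psi'\partial_1\Gamma_0+\tfrac12y^{-1/2}\phi'''X\psi'\partial_1L\delta.
$$
The middle term equals $-\int\Gamma_0(\psi'\partial_1X+X\psi''\partial_1\delta)$. By \eqref{Bookkeeping},
$$
|I_1|\lesssim\int\Theta(\Theta+Z+R).
$$

In $I_2$ we integrate by parts in $L$ and in $\partial_1$. Since $|\partial_2Y|\lesssim\bG\bH$ and $\psi|e_2|\lesssim R\bH$,
\begin{align*}
I_2&=\int-2U_1^2-\psi'YL\delta+\tfrac12\phi''\psi'\partial_1\delta\,\partial_2Y+\psi e_2\\
&\leq\int-2U_1^2+2\alpha U_1U_2+C(\Theta+R)\bH.
\end{align*}

In $I_3$ we integrate by parts in $L$, use \eqref{Transport}, and then integrate by parts in $\partial_2$:
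$$
I_3=\int-2X\psi''(L\delta)^2-2\psi'YL\delta-2\psi'e_1L\delta+\partial_1X\,\partial_2(\phi''\psi'L\delta).
$$
The first three integrands add up to at most $-2\alpha U_2^2+4\alpha U_1U_2+CU_2R$. By \eqref{Tilt},
$$
|\partial_2(\phi''\psi'L\delta)|\lesssim\rho^{-1-\alpha}\Gamma+\rho^{-2-\alpha}\Gamma|L\delta|+y^{-1/2}\rho^{-1-\alpha}|L\delta|.
$$
Since $|\partial_1X|\leq2|G|\bG$, the fourth integrand is $O(\Theta Z+U_2\Theta+U_2R)$.

Now $6\alpha U_1U_2\leq U_1^2+\alpha U_2^2$, because $\alpha\leq1/9$. The remaining terms containing $U_2$ are absorbed by the other copy of $\alpha U_2^2$, and we arrive at
$$
yI'(y)\leq-\int\rho^{-\alpha}|H|^2+C\int(\Theta^2+Z^2+R^2+\bH^2).
$$
We have $I\geq0$, and $I(1)\lesssim|E|$ by \eqref{Rbound}. Integrate with respect to $dy/y$, and use \eqref{Planch}, \eqref{Rbound} and the two propositions. This gives $\int\rho^{-\alpha}|H|^2d\bm\lesssim|E|$, and Theorem \ref{Key} follows on letting $\kappa\to0$.

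\subsection{The interference term: proof of Proposition \ref{Interference}}

Let $0<\kappa\leq1$, and define $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and $\Psi''(X)=(X+\kappa)^{\alpha-1}$. Since $X\lesssim1$, we have, uniformly in $\kappa$,
$$
0\leq\Psi'\lesssim1,\qquad X\Psi''\lesssim1,\qquad X|\Psi'''|\leq(1-\alpha)\Psi''.
$$

We record two consequences of \eqref{Grad} and \eqref{Lap}. First, let $\Phi:=X\Psi'-\Psi$. Then $\Phi/X$ is a smooth function of $X$, with derivative $\Psi''-\Phi/X^2$. Writing $\nabla=(\partial_1,\partial_2)$, we find that
$$\nabla\cdot\big((\Phi/X)\nabla X\big)=\Psi''|\nabla X|^2-2\Phi,$$
and therefore
\begin{equation}\label{Carlen}
2\int\Phi=\int\Psi''\big((\partial_1X)^2+(\partial_2X)^2\big).
\end{equation}
Second,
$$
\Delta[\Psi'(X)]=\Psi''(4|\Xi G|^2-2X)+4X\Psi'''|\Xi G|^2\geq4\alpha\Psi''|\Xi G|^2-2X\Psi''.
$$
Multiplying by $|H|^2$ and integrating by parts gives
\begin{equation}\label{Zeros}
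4\alpha\int\Psi''|\Xi G|^2|H|^2\leq\int\Psi'\Delta|H|^2+2X\Psi''|H|^2\lesssim\int\bH^2.
\end{equation}

Now let $J(y):=\int\Psi(X)$. By \eqref{Evolution}, $yJ'(y)=J_1+J_2$, where
\begin{align*}
J_1&:=\int-\tfrac12\Phi+\tfrac14\Psi'(\partial_1^2-\partial_2^2)X,\\
J_2&:=\int\Psi'\big(-2|H|^2+LY-\tfrac12\phi''\partial_1\partial_2Y+e_2\big).
\end{align*}
After an integration by parts and an application of \eqref{Carlen}, the terms in $\partial_2X$ cancel exactly:
$$
J_1=-\tfrac12\int\Psi''(\partial_1X)^2.
$$
In $J_2$ we integrate by parts and use \eqref{Transport}, as we did for $I_2$ and $I_3$:
$$
J_2=\int-2\Psi'|H|^2-\Psi''Y^2-\Psi''Ye_1+\Psi'e_2+\tfrac12\partial_1X\big[\partial_2(\phi''\Psi''Y)+\phi''\Psi''\partial_2Y\big].
$$
The first two integrands are non-positive, and the next two are $O(R\bH)$. Since $|Y\partial_2X|\leq4X|\Xi G||H|$, the expression in square brackets is
$$O\big(\Psi''|G|\bH+\Psi''|\Xi G||H|\big).$$
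By the Cauchy--Schwarz inequality, the bound $X\Psi''\lesssim1$ and \eqref{Zeros},
$$
yJ'(y)\leq-\tfrac14\int\Psi''(\partial_1X)^2+C\int(R^2+\bH^2).
$$
We have $J\geq0$ and $J(1)\lesssim\int X\,d\mu_1\lesssim|E|$. Integrating with respect to $dy/y$ and letting $\kappa\to0$ proves the proposition. \qed

\subsection{The coherent tubes: proof of Proposition \ref{Gain}}

For $0<\epsilon\leq1$ and $D\geq2$ let
$$
\CB:=\{P\in\CP:\ \delta(P)\leq\epsilon,\ d_D(P)>\epsilon/D\}.
$$
We shall prove that
\begin{equation}\label{Exceptional}
\int_{\CB}\Gamma^2\,d\bm\lesssim D^{66}\epsilon^{1/6}|E|.
\end{equation}
This implies the proposition. Indeed, Lemma \ref{Pointwise} shows that $\bG/\delta\lesssim1$ everywhere, and that $\bG/\delta\lesssim D^{-1/4}$ on $\{\epsilon/2<\delta\leq\epsilon\}\setminus\CB$. Taking $D=2\epsilon^{-1/400}$ and using \eqref{Orth},
$$
\int_{\{\epsilon/2<\delta\leq\epsilon\}}\Theta^2\,d\bm\lesssim\epsilon^{-4\alpha}\big(D^{-1/4}+D^{66}\epsilon^{1/6}\big)|E|\lesssim\epsilon^{1/1600-4\alpha}|E|.
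$$
As $4\alpha<1/1600$, we may sum over dyadic $\epsilon$.

By inner regularity, it is enough to prove \eqref{Exceptional} with $\CB$ replaced by an arbitrary compact subset $\CB_0$.

\subsubsection{Selection}

Let $T^*(P):=z+\Lambda\big((-2D,2D)\times(-D_0,D_0)\big)$. Write $P\sim P'$ if
$$
T^*(P)\cap T^*(P')\neq\emptyset\qquad\text{and}\qquad|v-v'|<6D\min(y,y')^{-1/2}.
$$
This relation is open, symmetric and reflexive. Choose $P_1\in\CB_0$ with $y$ maximal, discard all points related to $P_1$, and repeat with the compact set that remains. The process stops, since otherwise the chosen points would accumulate. We obtain finitely many pairwise unrelated points $P_i=(z_i,v_i,y_i)$ such that $\CB_0$ is covered by the sets
$$
\CB_i:=\{P\in\CP:\ P\sim P_i,\ y\leq y_i,\ \delta(P)\leq\epsilon\}.
$$
We write $\Lambda_i:=\Lambda_{v_i,y_i}$ and $r_i:=\sqrt{y_i}$.

\subsubsection{Counting the selected tubes}

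We claim that
\begin{equation}\label{Count}
\sum_iy_i^{3/2}\lesssim D^5\epsilon^{-1}|E|.
\end{equation}
Let $\mathcal J_i$ be the set of $t\in\R$ for which some $(a,n)$ satisfies \eqref{Coherent} at $P_i$ and has $z_i-\Lambda_ia\in\R\times\{t\}$. Since $d_D(P_i)>\epsilon/D$, we have $|\mathcal J_i|\geq\epsilon y_i/(4D^3)$.

Fix $t$. For each $i$ with $t\in\mathcal J_i$, choose such a pair $(a,n)$, and define $x_i'$ and $\xi_i$ by
$$(x_i',t)=z_i-\Lambda_ia,\qquad\xi_i=v_i+n/r_i.$$
The segment $(x_i'-r_i,x_i'+r_i)\times\{t\}$ lies in $T^*(P_i)$. If $i\neq j$ and $|\xi_i-\xi_j|\leq4/\min(r_i,r_j)$, then $|v_i-v_j|<6D/\min(r_i,r_j)$. As $P_i$ and $P_j$ are unrelated, the two segments are disjoint. Lemma \ref{Bessel}, with $u=g(\cdot,t)$ and $\eta=1/D$, now gives
$$
\sum_{i:\,t\in\mathcal J_i}r_i\lesssim D^2\int1_E(x,t)\,dx.
$$
Integrating in $t$ proves \eqref{Count}.

\subsubsection{The contribution of one selected tube}

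We claim that
\begin{equation}\label{OneTube}
\int_{\CB_i}\Gamma^2\,d\bm\lesssim D^{61}\epsilon^{7/6}y_i^{3/2}.
\end{equation}
Together with \eqref{Count}, this proves \eqref{Exceptional}.

Let $W(a):=\la a_1\ra^{-14}e^{-a_2^2/5}$, and define $W_i$ by $W_i(z_i+\Lambda_ia):=W(a)$. Let $P\in\CB_i$. Since $y\leq y_i$ and $|v-v_i|<6D/\sqrt y$, every $a\in\R^2$ satisfies $\Lambda a=\Lambda_ia'$ with
$$
|a_1'|\leq|a_1|+CD|a_2|,\qquad|a_2'|\leq|a_2|.
$$
As $T^*(P)$ meets $T^*(P_i)$, it follows that $z=z_i+\Lambda_ia^0$ with $|a^0_1|\lesssim D^2$ and $|a_2^0|\leq2D_0$. Thus $W_i(z-\Lambda a)=W(a^0-a')$. We have
$$\tfrac15(|a_2|+2D_0)^2\leq\tfrac29a_2^2+8D_0^2\qquad\text{and}\qquad e^{8D_0^2}=D^{32},$$
so
$$
1\lesssim D^{60}\la a_1\ra^{14}\la a_2\ra^{14}e^{2a_2^2/9}\,W_i(z-\Lambda a).
$$
Insert this in \eqref{CS} to get
$$
\Gamma(P)^2\lesssim D^{60}\epsilon^{1/2}\int\la a_1\ra^{-2}\la a_2\ra^{18}e^{-a_2^2/36}\,(\nu W_i)(z-\Lambda a)\,da.
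$$
The kernel here is integrable, and for each $y$ the variable $v$ ranges over an interval of length $12D/\sqrt y$. By \eqref{Carleson},
$$
\int_{\CB_i}\Gamma^2\,d\bm\lesssim D^{61}\epsilon^{1/2}\int_0^{y_i}\!\!\int\nu W_i\,dz\,\frac{dy}y\lesssim D^{61}\epsilon^{1/2}\int_EW_i.
$$
Finally, $W^3K^{-2}\sim\la a_1\ra^{-2}e^{-a_2^2/10}$ is integrable. Hölder's inequality and \eqref{Compare} give
$$
\int_EW_i=y_i^{3/2}\,W\star1_E(P_i)\lesssim y_i^{3/2}\big(K\star1_E(P_i)\big)^{2/3}\lesssim y_i^{3/2}\epsilon^{2/3}.
$$
This proves \eqref{OneTube}. Proposition \ref{Gain}, and with it Theorem \ref{Key}, is now established. \qed

\appendix

\section{The heat extension: proof of Lemma \ref{Heat}}\label{app:heat}

Let $p_y$ be the heat kernel in the variable $x$, so that $h=h_y=p_y*1_E$. Hölder's inequality gives $|\partial_1h|+|\partial_1^2h|\lesssim h^{3/4}$, which implies the boundedness assertions. For any exponent $r$,
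$$
(y\partial_y-\partial_1^2)h^r=r(1-r)h^{r-2}(\partial_1h)^2.
$$
With $r=3/4$ this shows that $y\partial_yb\geq\partial_1^2b$. With $r=9/8$ it shows that $\nu/y=4(\partial_x^2-\partial_y)h^{9/8}$. Since $h^{9/8}\leq h$,
$$
\int_0^{y_0}\!\!\int\nu W\,dz\,\frac{dy}y\leq4\int_EW+4\int_0^{y_0}\!\!\int h\,|\partial_x^2W|\,dz\,dy.
$$
For $W$ as in the lemma, $|\partial_x^2W|\lesssim W/y_0$, and $p_y*W\lesssim W$ when $y\leq y_0$. This proves \eqref{Carleson}. The same computation with $W=1$ gives
\begin{equation}\label{A1}
\int_0^\infty\!\!\int(\partial_1b)^2\,dz\,\frac{dy}y\leq\int_0^\infty\!\!\int\nu\,dz\,\frac{dy}y\leq4|E|.
\end{equation}

Next, $\partial_x^2h_{2y}=p_y'*\partial_xh_y$ and $p_y*h_y^{1/2}\leq h_{2y}^{1/2}$. By the Cauchy--Schwarz inequality,
$$
h_{2y}^{-1/2}(\partial_x^2h_{2y})^2\leq\frac{(p_y')^2}{p_y}*\big(h_y^{-1/2}(\partial_xh_y)^2\big).
$$
The kernel on the right has integral $1/(2y)$. As $y\partial_yb=\frac34h^{-1/4}\partial_1^2h$, we deduce from \eqref{A1} that
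\begin{equation}\label{A2}
\int_0^\infty\!\!\int(y\partial_yb)^2\,dz\,\frac{dy}y\lesssim|E|.
\end{equation}

To prove \eqref{Half}, fix $(\xi,\tau)$ with $\xi\neq0$, and regard $B:=\widehat b(\xi,\tau)$ as a function of $y$. Put
$$
Q:=\int_0^\infty\big(y\xi^2|B|^2+|y\partial_yB|^2\big)\frac{dy}y.
$$
There is $y'\in[\xi^{-2},2\xi^{-2}]$ with $|B(y')|^2\lesssim Q$. By the Cauchy--Schwarz inequality, $|B(y)|^2\lesssim Q\,(1+\log(1/y\xi^2))$ for $y\leq\xi^{-2}$. For larger $y$ we have $\sqrt y|\xi|\leq y\xi^2$. Hence $\int_0^\infty\sqrt y|\xi||B|^2\,dy/y\lesssim Q$. Integrating in $(\xi,\tau)$ and using \eqref{A1} and \eqref{A2} completes the proof. \qed

\section{Small exponents}\label{app:small}

\begin{proposition}
There is $s_0>1$ such that \eqref{Weak} is false for $1\leq s<s_0$.
\end{proposition}

\begin{proof}
For $u\in L^2(\mathbb S^1)$ let $\mathcal Eu(z):=\int_{\mathbb S^1}e^{-iz\cdot e}u(e)\,de$. The main theorem of \cite{CFKOZZ}, applied to the circle, provides $c_0>0$ with the following property. For all large $R$ there are a function $u$ with $\|u\|_2=1$, and a weight $w$ supported in $B(0,R)$ with all line integrals at most $1$, such that
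\begin{equation}\label{Counter}
\int|\mathcal Eu|^2w\gtrsim R^{c_0}.
\end{equation}
The function $\mathcal Eu$ is a fixed multiple of $\mathcal Eu*1_{B(0,1)}$. We may therefore replace $w$ by $w*1_{B(0,1)}$. Then \eqref{Counter} persists, $w$ is supported in $B(0,2R)$, and both $w$ and its line integrals are $O(1)$.

Let $N:=R^4$, and define $f$ in polar coordinates by $f(re):=e^{-ir}u(e)1_{[N,2N]}(r)$. The kernel of $S$ is $|z|^{-3/2}(ce^{i|z|}+\overline ce^{-i|z|})+O(|z|^{-5/2})$, with $c\neq0$. For $|z|\leq2R$ and $r\sim N$ we have $|z-re|=r-z\cdot e+O(R^{-2})$. The term containing $\overline c$ oscillates in $r$, and we obtain
$$
Sf(z)=c'N^{1/2}\big(\mathcal Eu(z)+O(R^{-2})\big),\qquad|z|\leq2R,
$$
with $c'\neq0$. A rectangle meeting the supports of both $f$ and $w$ has length $\gtrsim N$, so $\CN w^s\lesssim1/N$ on the support of $f$. Since $\|f\|_2\sim N$, the inequality \eqref{Weak} would give
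$$w(\{|\mathcal Eu|>\lambda\})\lesssim\lambda^{-2}N^{1-1/s}\qquad\text{for }\lambda\geq1/R.$$
As $|\mathcal Eu|\lesssim1$ and $\int w\lesssim R$, it would follow that $\int|\mathcal Eu|^2w\lesssim R^{4(1-1/s)}\log R$. This contradicts \eqref{Counter} when $4(1-1/s)<c_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} D. Beltran. Control of pseudodifferential operators by maximal functions via weighted inequalities. \emph{Trans. Amer. Math. Soc.} 371, 2019.

\bibitem{BB} D. Beltran and J. Bennett. Subdyadic square functions and applications to weighted harmonic analysis. \emph{Adv. Math.} 307, 2017.

\bibitem{BCSV} J. Bennett, A. Carbery, F. Soria and A. Vargas. A Stein conjecture for the circle. \emph{Math. Ann.} 336, 2006.

\bibitem{Ca} H. Cairo. A counterexample to the Mizohata--Takeuchi conjecture. arXiv:2502.06137.

\bibitem{CFKOZZ} H. Cairo, I. Gottlieb Fenves, V. Kovač, I. Oliveira, D. Zakharov and R. Zhang. Power loss for the local Mizohata--Takeuchi estimate on smooth hypersurfaces. arXiv:2611.22465.

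\bibitem{CZ} H. Cairo and R. Zhang. Power loss for the Mizohata--Takeuchi conjecture on $C^k$ convex hypersurfaces. arXiv:2512.08064.

\bibitem{Car} A. Carbery. A weighted inequality for the maximal Bochner--Riesz operator on $\R^2$. \emph{Trans. Amer. Math. Soc.} 287, 1985.

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang. Some sharp inequalities of Mizohata--Takeuchi-type. \emph{Rev. Mat. Iberoam.} 40, 2024.

\bibitem{CRS} A. Carbery, E. Romera and F. Soria. Radial weights and mixed norm inequalities for the disc multiplier. \emph{J. Funct. Anal.} 109, 1992.

\bibitem{CS} A. Carbery and A. Seeger. Weighted inequalities for Bochner--Riesz means in the plane. \emph{Q. J. Math.} 51, 2000.

\bibitem{Carl} E. A. Carlen. Some integral identities and inequalities for entire functions and their application to the coherent state transform. \emph{J. Funct. Anal.} 97, 1991.

\bibitem{Ch} M. Christ. On almost everywhere convergence of Bochner--Riesz means in higher dimensions. \emph{Proc. Amer. Math. Soc.} 95, 1985.

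\bibitem{Co} A. Córdoba. The Kakeya maximal function and the spherical summation multipliers. \emph{Amer. J. Math.} 99, 1977.

\bibitem{CF} A. Córdoba and C. Fefferman. A weighted norm inequality for singular integrals. \emph{Studia Math.} 57, 1976.

\bibitem{Fe} C. Fefferman. The multiplier problem for the ball. \emph{Ann. of Math.} 94, 1971.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang. Improved decoupling for the parabola. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem{Kr1} S. Król. Fourier multipliers on weighted $L^p$ spaces. \emph{Math. Res. Lett.} 21, 2014.

\bibitem{Kr2} S. Król. A counterexample to the weighted endpoint estimate for the Rubio de Francia square function. arXiv:2612.02871.

\bibitem{LT} M. Lacey and C. Thiele. A proof of boundedness of the Carleson operator. \emph{Math. Res. Lett.} 7, 2000.

\bibitem{LRS} S. Lee, K. M. Rogers and A. Seeger. Improved bounds for Stein's square functions. \emph{Proc. Lond. Math. Soc.} 104, 2012.

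\bibitem{PV} S. Petermichl and A. Volberg. Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular. \emph{Duke Math. J.} 112, 2002.

\bibitem{SS} V. Shakhmurov and R. Shahmurov. A counterexample to Rubio de Francia's weighted Littlewood--Paley conjecture. arXiv:2611.36754.

\bibitem{St} E. M. Stein. Some problems in harmonic analysis. In \emph{Harmonic analysis in Euclidean spaces}, Proc. Sympos. Pure Math. 35, Part 1. Amer. Math. Soc., 1979.

\end{thebibliography}

\end{document}
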